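\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Zt}{\mathcal Z}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Ot}{\mathcal O}
\newcommand{\Lv}{\mathfrak L}
\newcommand{\p}{\partial}

\title{Completely integrable and nowhere solvable $CR$ structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}
\subsection*{History and motivation}
Nirenberg \cite{Ni} found a smooth strictly pseudoconvex $CR$ structure on $\R^3$ whose $CR$ functions near the origin are all constant. His example raised two questions: for which Levi forms can solutions be missing, and how many of them can be lost?

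In dimension three all solutions can be lost, on every open set \cite{JT2}, and even in the class of distributions \cite{Ro}; see \cite{Cu} for a recent variant. In higher $CR$ dimension a perturbation must remain formally integrable, so it cannot simply be cut off. Non embeddable Lorentzian hypersurfaces were constructed in \cite{JT1,JT3,Le,Hi,BH2}, and some structures of higher codimension in \cite{Me}. Hill and Nacinovich \cite{HN} considered an arbitrary structure which is Lorentzian at a point $p_0$. Their main theorem asserts that, after a perturbation which is flat at $p_0$, the differentials at $p_0$ of the $C^1$ solutions span at most a line. They make these differentials vanish for hypersurfaces, and in higher codimension when there is a suitable $CR$ map to a minimal manifold. They also give a structure on the Lorentzian quadric which is not embeddable along a hyperplane section.

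On the positive side, strictly pseudoconvex hypersurfaces of dimension at least seven are locally embeddable \cite{Ku,Ak,We}, and so are hypersurfaces with three Levi eigenvalues of each sign \cite{Ca}. The five dimensional strictly pseudoconvex case has been a long standing open problem (see \cite{BHN,GW}); the homotopy formula used in \cite{We} does not exist there \cite{NR}. When there are only two eigenvalues of each sign, the closest result we know concerns compactly supported deformations of quadrics \cite{BH1}.

\subsection*{Contents of the paper}
We answer both questions, for every $CR$ dimension and codimension. Notation is fixed in \S\ref{s1}.

In \S\ref{s2} we strengthen the main theorem of \cite{HN}. Any structure which is Lorentzian at $p_0$ has a perturbation, flat at $p_0$, for which \emph{every distribution solution on every open set is locally constant} (Theorem~\ref{thmA}).

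In \S\ref{s3} and \S\ref{s4} we prove a converse. \emph{If the Levi form at each nonzero characteristic covector at $p_0$ has at least two positive eigenvalues or is negative definite, then the structure is embeddable at $p_0$} (Theorem~\ref{thmB}). This is Kohn's condition $Y(1)$. It covers strictly pseudoconvex manifolds of dimension five, and $2$-concave manifolds of any codimension.

In \S\ref{s5} we show that there is no intermediate case: a Levi form, degenerate or not, either satisfies $Y(1)$ or is the Levi form of a structure having only locally constant solutions (Theorem~\ref{thmC}). We end with such a structure on the whole Lorentzian quadric.

The perturbations of \S\ref{s2} are modelled on those of \cite{Hi,HN}, and the test functions on those of H\"ormander \cite{Ho1}. The plan of extending the structure to a complex one on a tapered collar, with an anisotropic metric, is Catlin's \cite{Ca}. Our basic estimate is of the type of \cite{Ho2}, with an auxiliary matrix as in \cite{HR}. The new point is that we do not solve the linearized equation exactly, which is where a third eigenvalue is needed. By an argument in the style of Agmon \cite{Ag}, the error decays slightly faster than the weight requires. We can then increase the weight and repeat, with a summable loss of domain.

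We note one conflict with the literature. A passing remark in \cite[\S2]{BHN} asserts, with references but no construction, that non embeddable $2$-concave hypersurfaces exist. With the usual meaning of $2$-concavity, this is incompatible with Theorem~\ref{thmB}. We have not been able to trace such an example; all the non embeddable structures known to us violate $Y(1)$.

\section{$CR$ manifolds and their Levi forms}\label{s1}
Let $n,k\ge1$, $m=2n+k$ and $\nu=n+k$. A $CR$ structure of type $(n,k)$ on a smooth $m$-manifold $M$ is a smooth involutive subbundle $\Zt\subset\C TM$ of rank $n$, with $\Zt\cap\bar\Zt=0$. A function or distribution is $CR$ if the sections of $\Zt$ annihilate it. The structure is \emph{embeddable at $p_0$} if near $p_0$ there are $\nu$ $CR$ functions of class $C^\infty$ with linearly independent differentials. A real covector $\xi$ annihilating $\Zt$ is \emph{characteristic}, and its Levi form is
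\[
\Lv_\xi(Z_1,Z_2)=i\xi([Z_1,\bar Z_2]),\qquad Z_1,Z_2\in\Zt .
\]

\begin{dfn}
The structure is \emph{Lorentzian} at $p_0$ if some $\Lv_\xi$ at $p_0$ has one positive and $n-1$ negative eigenvalues. It satisfies $Y(1)$ at $p_0$ if, for each characteristic $\xi\ne0$ at $p_0$, the form $\Lv_\xi$ has at least two positive eigenvalues or is negative definite. It is \emph{nowhere solvable} if every $CR$ distribution on every open set is locally constant.
\end{dfn}

We call a function \emph{flat} on a set if it vanishes there to infinite order. We shall use three standard facts.

(F1) Every $CR$ structure agrees to infinite order at $p_0$ with one that is embeddable at $p_0$ \cite[Lemma 2.5]{HN}.

(F2) Let $(x',x'')$ be coordinates in which no nonzero characteristic covector is a combination of the $dx'$. If $u$ is a $CR$ distribution and $\chi$ a cutoff function, then for large $j$ the product $\chi u$ is a $C^2$ function of $x'$ with values in the Sobolev space $H^{-j}$ of the variables $x''$. Indeed, the wave front set of $u$ is characteristic. So $\widehat{\chi u}$, which has polynomial growth, decreases rapidly in a cone $|\xi''|\le c|\xi'|$.

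(F3) A formally integrable almost complex structure of class $C^{2\nu+1}$ on an open subset of $\R^{2\nu}$ has local holomorphic coordinates of class $C^1$ \cite{NN,NW}.

\section{Lorentzian structures whose solutions are all constant}\label{s2}

\begin{thm}\label{thmA}
Let $M$ be a $CR$ manifold of type $(n,k)$, Lorentzian at $p_0$. On a neighborhood $U$ of $p_0$ there is a nowhere solvable $CR$ structure of type $(n,k)$ with the same Taylor series at $p_0$ as the given one. If $M$ is embeddable at $p_0$, then, with $U$ fixed, the new structure can be taken arbitrarily close to the given one in $C^\infty(\bar U)$.
\end{thm}

\subsection{A linear family of perturbations}
Let $U=B\times B'$ be a product of open balls in $\C^n_z\times\R^k_t$. Consider on $\bar U$ the structure with $CR$ functions
\[
\zeta=(z,w),\qquad w=t+iF(z,t),
\]
where $F$ is smooth and $\R^k$-valued, with $\|F_t\|<1$. Let $T_1,\dots,T_\nu,L_1,\dots,L_n$ be the frame dual to $d\zeta_1,\dots,d\zeta_\nu,d\bar z_1,\dots,d\bar z_n$. The $L_j$ span $\Zt$. With $\xi_a=\xi(\p_{t_a})$, we have
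\begin{equation}\label{levi}
\Lv_\xi(L_i,L_j)=-2\sum\nolimits_a\xi_a\,\p_{\bar z_i}\p_{z_j}F_a
\end{equation}
at the points where $dF=0$, and everywhere if $F$ is independent of $t$.

Call a smooth function on $\bar U$ \emph{admissible} if its differential is a combination of $d\zeta_1,\dots,d\zeta_\nu,d\bar z_1$. If $\sigma=(\sigma_1,\dots,\sigma_\nu)$ has admissible components, the forms
\begin{equation}\label{theta}
\theta_l=d\zeta_l-\sigma_l\,d\bar z_1,\qquad 1\le l\le\nu,
\end{equation}
satisfy $d\theta_l=-\sum_j(T_j\sigma_l)\,\theta_j\wedge d\bar z_1$. Hence their annihilator $\Zt^\sigma$ is involutive. It is spanned by
\[
Y^\sigma=L_1+\sum\nolimits_l\sigma_lT_l,\quad L_2,\ \dots,\ L_n .
\]
We always assume $|\sigma_1|<1$. Then these fields, their conjugates and the $\p_{t_a}$ form a frame, so $\Zt^\sigma$ is a $CR$ structure. Let $\xi^\sigma$ be its characteristic form with $\xi^\sigma(\p_{t_a})=\delta_{1a}$.

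We say that $z^0\in B$ is a \emph{peak point} if there are $c>0$ and admissible functions $\psi_{t'}$, depending smoothly on $t'\in B'$, such that
\begin{equation}\label{peak}
\begin{gathered}
\psi_{t'}(z^0,t')=0,\qquad (\p_t\psi_{t'})(z^0,t')=(1,0,\dots,0),\\
\im\psi_{t'}(z,t)\ge c\,(|z-z^0|^2+|t-t'|^2)\quad\text{on }\bar U.
\end{gathered}
\end{equation}
For a distribution $u$ with compact support in $U$, let $\|u\|_{[j]}$ be its $C^2$ norm as a function of $z$ with values in $H^{-j}(\R^k)$.

\begin{lem}\label{beam}
Let $z^0$ be a peak point, and let $\Lv_{\xi^\sigma}(Y^\sigma,Y^\sigma)>0$ on $\Gamma=\{z^0\}\times B'$. Fix $\chi\in C_c^\infty(B')$, integers $1\le l\le\nu$ and $j\ge1$, and a neighborhood $\omega$ of $z_1^0$ in $\C$. There are an admissible $\sigma'$, arbitrarily close to $\sigma$ in $C^\infty(\bar U)$ and equal to $\sigma$ for $z_1\notin\omega$, and a function $g\in C_c^\infty(U)$ supported in $\{|z-z^0|<1/j\}\times\supp\chi$, such that
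\begin{equation}\label{test}
\big|\langle Y^{\sigma'}u,g\rangle-\langle (T_lu)(z^0,\cdot),\chi\rangle\big|\le \|u\|_{[j]}/j
\end{equation}
whenever the right hand side is finite.
\end{lem}

\begin{proof}
Write $Y=Y^\sigma$ and $\xi=\xi^\sigma$. At $(z^0,t')$ the covectors $d\psi_{t'}$ and $\xi$ are real, annihilate $L_2,\dots,L_n$, and agree on the $\p_{t_a}$. After adding to $\psi_{t'}$ a term $\re(b(t')(z_1-z_1^0))$, we may therefore assume that they are equal.

Next we construct a smooth $\varphi$ such that $Y\varphi$ is flat on $\Gamma$ and
\begin{equation}\label{phase}
\varphi=-t_1,\ \ d\varphi=-\xi\ \text{ on }\Gamma,\qquad
\im\varphi=c(t)|z-z^0|^2+O(|z-z^0|^3),
\end{equation}
with $c(t)>0$. We work with formal series in $z-z^0$, $\bar z-\bar z^0$, whose coefficients are smooth in $t$. Since $Y\bar z_1=1$, recursion on the power of $\bar z_1-\bar z_1^0$ solves $Y\varphi=0$ with arbitrary data on $\bar z_1=\bar z_1^0$. Choose the data so that, on $\Gamma$, $\varphi=-t_1$ and $d\varphi+\xi$ is a multiple of $d\bar z_1$. This multiple annihilates $Y$, so it is zero.

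Now $\im\varphi$ starts with a quadratic form $Q_t(z-z^0)$. Let $Y_0$ be the constant field on $\C^n$ obtained from $Y(z^0,t)$ by dropping the $\p_t$ components. On $\Gamma$,
\[
\bar Y_0Y_0Q_t=\bar YY\im\varphi=-\tfrac1{2i}[\bar Y,Y]\bar\varphi=\tfrac12\Lv_\xi(Y,Y)>0 .
\]
Define $c(t)>0$ by requiring that $\bar Y_0Y_0$ annihilate $c(t)|\cdot|^2-Q_t$. In suitable real linear coordinates on $\C^n\simeq\C\times\R^{2n-2}$, the field $Y_0$ is the Cauchy--Riemann operator of the first factor. It follows that $c(t)|\cdot|^2-Q_t=\im q_t$ for a complex quadratic form $q_t$ with $Y_0q_t=0$. This linear problem has constant rank, so $q_t$ can be taken smooth in $t$. The formal solution with the same Cauchy data as $q_t(z-z^0)$ has leading term $q_t$. Adding it to $\varphi$ and applying Borel's lemma, we get \eqref{phase}.

For $v=(v',v'')\in\C^n\times\R^k$ put
\[
\Theta(t,v)=t_1+v_1''+\psi_{t+v''}(z^0+v',t)+\varphi(z^0+v',t).
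\]
By \eqref{peak} and \eqref{phase}, both $\Theta$ and $d_v\Theta$ vanish at $v=0$. Moreover $\im\Theta\ge c'|v|^2$ for small $v'$, locally uniformly in $t$. If $\Theta_2$ is the quadratic part of $\Theta$ in $v$, the Gaussian integral $G(t)=\int e^{i\Theta_2(t,v)}dv$ is thus smooth and never zero.

The same formal procedure gives a smooth amplitude $A$, equal to $\chi/G$ on $\Gamma$, with ${}^tYA$ flat on $\Gamma$. We take it supported in the product of a very small ball about $z^0$ with $\supp\chi$. Choose $\chi_0\in C_c^\infty(\omega)$ with $\chi_0(z_1)=1$ on $\supp A$, and $\chi_1\in C_c^\infty(B')$ equal to $1$ near $\supp\chi$. For a fixed integer $K$ and large $\lambda$, set
\[
e_\lambda=\chi_0(z_1)\int\chi_1(t')\,e^{i\lambda(t_1'+\psi_{t'})}dt',\qquad
g=\lambda^{K+m/2}Ae^{i\lambda\varphi},
\]
and obtain $\sigma'$ by adding $\lambda^{-K}e_\lambda$ to $\sigma_l$. This term is admissible, and is $O(1/\lambda)$ in $C^{K-1}$. We have
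\[
\langle Y^{\sigma'}u,g\rangle=\langle u,{}^tYg\rangle+\lambda^{m/2}\langle T_lu,e_\lambda Ae^{i\lambda\varphi}\rangle .
\]
By flatness and \eqref{phase}, ${}^tYg\to0$ in $C^\infty$ as $\lambda\to\infty$. The second term equals
\[
\int_{\R^m}\big\langle (T_lu)(z^0+\lambda^{-1/2}v',\cdot),\Phi_\lambda(\cdot,v)\big\rangle\,dv,
\]
where
\[
\Phi_\lambda(t,v)=A(z^0+\lambda^{-1/2}v',t)\,\chi_1(t+\lambda^{-1/2}v'')\,e^{i\lambda\Theta(t,\lambda^{-1/2}v)} .
\]
All $t$-derivatives of $\Theta$ are $O(|v|^2)$. Hence, in $H^{j+1}(\R^k)$, the function $\Phi_\lambda(\cdot,v)$ has norm at most $Ce^{-c'|v|^2/2}$ and converges to $(\chi/G)e^{i\Theta_2(\cdot,v)}$. As a function of $z$ with values in $H^{-j-1}$, $T_lu$ is bounded and Lipschitz, with constants at most $C\|u\|_{[j]}$. By dominated convergence, the integral tends to $\langle(T_lu)(z^0,\cdot),\chi\rangle$, uniformly for $\|u\|_{[j]}\le1$. It suffices to take first $K$ and then $\lambda$ large.
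\end{proof}

\subsection{Removing all solutions}
\begin{lem}\label{sum}
Suppose that the peak points are dense in $B$, and that $\Lv_{\xi^0}(L_1,L_1)>0$ on $\bar U\cap\{z_1\ne0\}$. Then there are arbitrarily small admissible $\sigma$, flat on $\{z_1=0\}$, for which $\Zt^\sigma$ is nowhere solvable.
\end{lem}

\begin{proof}
Fix a countable dense set of peak points with $z_1^0\neq0$. Fix also a countable set of test functions $\chi$ containing, for each closed rational ball in $B'$, a dense subset of the test functions supported in that ball. Enumerate the quadruples $(z^0,\chi,l,j)$. Starting from $\sigma=0$, apply Lemma~\ref{beam} to them in turn, with $\omega\Subset\C\setminus\{0\}$.

Each correction has compact support in $\bar U\cap\{z_1\ne0\}$. If it is small, it preserves the positivity of $\Lv_{\xi^\sigma}(Y^\sigma,Y^\sigma)$ on that set. Once $g$ is fixed, \eqref{test} persists, with $2/j$ in place of $1/j$, under changes of $\sigma'$ that are small in $C^{j+1}$. We can thus make the corrections sum in $C^\infty(\bar U)$ to a small $\sigma$, flat on $\{z_1=0\}$, for which all these weaker inequalities hold.

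Let $u$ be a $CR$ distribution for $\Zt^\sigma$ on an open set containing $\{z^0\}\times\supp\chi$. Multiply $u$ by a cutoff equal to $1$ near this compact set. By (F2), $\|u\|_{[j]}$ is finite for large $j$, and it decreases with $j$. Also $\langle Y^\sigma u,g\rangle=0$ for large $j$. Hence $\langle(T_lu)(z^0,\cdot),\chi\rangle=0$. By density and continuity in $z$, we get $T_lu=0$ on the domain of $u$, for all $l$. The $CR$ equations then give $L_1u=\dots=L_nu=0$, so $du=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By (F1) we may assume that $M$ is given as above, with $p_0=0$ and $F$ vanishing to second order there. Write $z'=(z_2,\dots,z_n)$. By \eqref{levi}, linear changes of coordinates and the addition of a holomorphic quadratic polynomial to $w_1$ give
\[
F_1=-|z_1|^2+|z'|^2+|t|^2+O(|(z,t)|^3).
\]
If $U$ is small, then $\Lv_{\xi^0}(L_1,L_1)>0$ on $\bar U$. For $p\in U$ define the row vector $\eta=(1,0,\dots,0)(I+F_t(p)^2)^{-1}$ and the functions
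\begin{gather*}
R(\zeta)=\eta\cdot\big(F(z,\re w)-\im w\big)+2|z_1|^2,\\
\psi_p=2i\Big(|z_1|^2-|z_1(p)|^2-\sum\nolimits_l\frac{\p R}{\p\zeta_l}(\zeta(p))\,(\zeta_l-\zeta_l(p))\Big).
\end{gather*}
The function $R$ is linear in $\im w$ and, for small $U$, uniformly convex in $(z,\re w)$. It equals $2|z_1|^2$ on $M$. So $\im\psi_p$ is the difference between $R$ and its tangent affine function at $\zeta(p)$, and is at least $c|(z,t)-p|^2$. Finally, at $p$,
\[
\p_t\psi_p=\eta(I-iF_t)(I+iF_t)=(1,0,\dots,0).
\]
Every point of $B$ is therefore a peak point, and Lemma~\ref{sum} applies.
\end{proof}

\begin{rmk}
Theorem~\ref{thmA} contains the theorems of \cite[\S\S3--5]{HN}, and its proof does not use them. This matters in higher codimension. In the notation of the arXiv version of \cite[\S3]{HN}, the structure written there has the first integrals $z_\nu$ and $z_i+\bar z_n\hat\psi_i(z_\nu)$, so a different perturbation is needed.
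\end{rmk}

\section{Weighted estimates on a collar}\label{s3}
In this section and the next, $M$ satisfies $Y(1)$ at $p_0$.

\subsection{Formal complexification}
By a \emph{form of degree $q$} we mean a $\C^\nu$-valued $(0,q)$-form $f=(f^1,\dots,f^\nu)$ on an open subset of $\C^\nu_\zeta$. Let $\p_l=\p/\p\zeta_l$ act on coefficients. With $\bar\p$ and the bracket
\[
[f,g]=\sum\nolimits_l\big(f^l\wedge\p_lg-(-1)^{\deg f\deg g}g^l\wedge\p_lf\big),
\]
the forms make up the Kodaira--Spencer differential graded Lie algebra. For $\mu=\sum\mu_jd\bar\zeta_j$ of degree one, put
\[
N=N(\mu)=\bar\p\mu+\tfrac12[\mu,\mu],\qquad \D=\D_\mu=\bar\p+[\mu,\cdot\,].
\]
Then
\begin{equation}\label{alg}
\D^2=[N,\cdot\,],\qquad \D N=0,\qquad N(\mu-\beta)=N-\D\beta+\tfrac12[\beta,\beta].
\end{equation}
A small $\mu$ defines an almost complex structure with $(0,1)$ fields $\p_{\bar\zeta_j}+\sum_l\mu_j^l\p_l$. The coefficients of $N$ are those of the commutators of these fields.

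Choose coordinates $x=(z,t)\in\C^n\times\R^k$ centered at $p_0$, in which $\Zt$ has a basis
\[
L_j=\p_{\bar z_j}+\sum\nolimits_lA_{jl}\p_{z_l}+\sum\nolimits_aB_{ja}\p_{t_a},\qquad A(0)=0,\quad B(0)=0 .
\]
By involutivity these fields commute. Put $w=t+iy$ and $\zeta=(z,w)$, and identify $M$ with $\{y=0\}$. Extend $A,B$ so that their $\bar w$-derivatives are flat on $M$; this also extends the $L_j$. Let $\mu_0$ be the form whose $(0,1)$ fields are
\[
X_j=L_j-\sum\nolimits_aB_{ja}\p_{\bar w_a}\quad(j\le n),\qquad X_{n+a}=\p_{\bar w_a}.
\]
The coefficients of $N_0=N(\mu_0)$ vanish on $M$, and their $\bar w$-derivatives are flat on $M$. Hence $N_0$ is flat on $M$.

\subsection{The collar and its norms}
For small $r,\varepsilon\in(0,1)$ put
\begin{gather*}
\rho=|y|,\quad \theta=y/\rho,\quad \ell=-\log\rho,\quad d=r^2-|x|^2,\quad h=\log(\varepsilon d^2/\rho),\\
\Omega=\{|x|<r,\ 0<\rho<\varepsilon d^2\},\qquad \Omega_\tau=\{h>\tau\}\cap\Omega .
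\end{gather*}
Each $\Omega_\tau\cup M$ contains a neighborhood of $0$ in $\C^\nu$. On $\Omega$ we use the fields and forms
\begin{align*}
E_j&=\rho^{1/2}L_j,& \omega^j&=\rho^{-1/2}d\bar z_j\qquad(j\le n),\\
E_{n+a}&=\rho\,\p_{\bar w_a},& \omega^{n+a}&=\rho^{-1}\Big(d\bar w_a-\sum\nolimits_jB_{ja}d\bar z_j\Big),
\end{align*}
so that $\sum\omega^j\otimes E_j=\sum d\bar\zeta_j\otimes X_j$. We declare the $\omega^j$ orthonormal. We write $E^I$ for a word of length $|I|$ in the $E_j,\bar E_j$, acting on the coefficients of a form in the basis $\omega^J$. Let $dV=\rho^{-n-2k}dx\,dy$ and
\[
|u|_l^2=\sum\nolimits_{|I|\le l}\int_\Omega|E^Iu|^2dV .
\]
All constants below are independent of $\varepsilon$, and of the quantities $\lambda,\tau,\alpha$ introduced later.

Let $\B$ be the algebra of smooth functions $b$ on $\Omega$ with every $E^Ib$ bounded. Direct differentiation shows that $\B$ contains the smooth functions of $(x,y,\theta,\rho^{1/2},\rho^{1/2}/d)$, and hence $E_j\ell$ and $E_jh$. Moreover
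\begin{equation}\label{logd}
E^I\log d=O(\rho^{1/2}/d)=O(\varepsilon^{1/2}),\qquad |I|\ge1 .
\end{equation}
The product of $\rho$ with a smooth field on $\C^\nu$ is a $\B$-combination of the $E_j,\bar E_j$. So are the commutators of the $E_j,\bar E_j$, and their divergences for $dV$ lie in $\B$. Differentiating the formulas for the $\omega^j$, we see that $\D_{\mu_0}-\sum\omega^j\wedge E_j$ has order zero and coefficients in $\B$. Likewise, the coefficients of $[f,g]$ are sums of terms
\begin{equation}\label{bil}
\rho^{-1}b\,(E^If)(E^Jg),\qquad b\in\B,\quad |I|+|J|\le1 .
\end{equation}

For smooth $u,v$ on $\Omega$ vanishing outside $\Omega_1$, we have
\begin{equation}\label{sob}
\sup|u|\le C|u|_{\nu+1},\qquad |uv|_l\le C|u|_{l'}|v|_l\quad\text{if } l'\ge\max(l,2\nu+1).
\end{equation}
To see this, fix $p\in\Omega_1$, and let $S_p$ be the linear map taking the standard basis of $\R^{2\nu}$ to the $\re E_j(p),\im E_j(p)$. Consider the chart $\varsigma\mapsto p+S_p\varsigma$, $|\varsigma|<c$, with $c$ small and fixed. In it $y$ varies by $O(c\rho(p))$ and $x$ by $O(c\rho(p)^{1/2})$. So $\rho$ and $d$ change by factors close to $1$, and the chart lies in $\Omega$. Since $\|S_p\|\le C\rho(p)^{1/2}$ and $\|S_p^{-1}\|\le C/\rho(p)$, the frame has uniformly smooth coefficients in $\varsigma$. Its determinant, and the density of $dV$, are comparable to $1$. Sobolev's inequality in this chart gives the first estimate, and the second follows by Leibniz's rule.

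Fix $s=3\nu+1$, and a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Choose $R_1\ge1$ and $R_{j+1}\ge R_j+1$ so that, on a fixed neighborhood of $0$, the Euclidean derivatives of $N_0$ of order at most $s$ are bounded by $e^{-2j\ell}$ for $\ell\ge R_j$. Define $W$ by $W(0)=0$ and $W'=\sum_j\vartheta(\cdot-R_j)$. Then $0\le W'(h)\le h$, the higher derivatives of $W$ are bounded, and $W'\to\infty$ at infinity. Since $h\le\ell$, and $W(\ell)\le j\ell$ for $\ell\le R_{j+1}$, we have
\begin{equation}\label{flat}
e^{W(h)}E^IN_0=O(\rho^K)\quad\text{for all $K$ and all } |I|\le s .
\end{equation}
Our weights and norms are
\[
\psi_{\lambda,\tau}=\lambda(h-\tau)+W(h)+\ell,\qquad
\|u\|_{l,\lambda,\tau}^2=\sum_{|I|\le l}\int_{\Omega_\tau}|E^Iu|^2e^{2\psi_{\lambda,\tau}}dV .
\]

Let $\eta\in(0,1)$ be a small constant. We call $\mu=\mu_0+\alpha$ \emph{close} if $\alpha$ is smooth on $\Omega$, vanishes outside $\Omega_1$, and satisfies $\|\alpha\|_{s+1,0,0}\le\eta$. Then $|\alpha/\rho|_{s+1}\le C\eta$. By \eqref{alg}, \eqref{bil} and \eqref{sob},
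\begin{equation}\label{small}
E^I(\alpha/\rho)=O(\eta)\ \ (|I|\le2),\qquad E^I(N/\rho)=O(\eta+\varepsilon)\ \ (|I|\le1).
\end{equation}
Write $\alpha=\sum\alpha_j\omega^j$ and $Y_j=E_j+\sum_l\alpha_j^l\p_l$, and let the $Y_j$ also act on coefficients in the basis $\omega^J$. Then $\D_\mu-\sum\omega^j\wedge Y_j$ is a bounded operator of order zero.

A star denotes the formal adjoint in $L^2(e^{2\psi_{\lambda,\tau}}dV)$; it does not depend on $\tau$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and product of this space, and set
\[
P=\D+\D^*,\qquad \Lambda=\lambda+W'(h).
\]

\subsection{A Carleman estimate}
\begin{lem}\label{carl}
Let $r,\varepsilon,\eta$ be small, $\lambda$ large and $\mu$ close. If $V=u+v$, with $u,v\in C_c^\infty(\Omega)$ of degrees $0$ and $2$, then
\begin{equation}\label{C}
\sqrt\lambda\,\|V\|\le C\|PV\| .
\end{equation}
The estimate also holds if $u,v$ are locally Lipschitz and vanish outside $\Omega_1$, and $\|V\|+\|PV\|<\infty$.
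\end{lem}

\begin{proof}
Write $[Y_i,\bar Y_j]=\sum_l(a_{ij}^lY_l+b_{ij}^l\bar Y_l)$; the coefficients are bounded. To a real function $\phi$ we attach the Hermitian matrix
\[
\phi_{ij}=Y_i\bar Y_j\phi-\sum\nolimits_lb_{ij}^l\bar Y_l\phi .
\]
We first compute $(\ell_{ij})$ when $\alpha=0$, using $L_j\rho=0$ and $\rho\,\p_{w_a}\ell=\frac i2\theta_a$. For $i,j\le n$, let $[L_i,\bar L_j]\equiv\sum_a c_{ij}^a\p_{t_a}$ modulo the $L_l,\bar L_l$. Then $\ell_{ij}=-\frac{\sqrt{-1}}2\sum_ac_{ij}^a\theta_a$. The mixed entries are $O(\rho^{1/2})$, and
\[
\ell_{n+a,n+b}=\rho^2\p_{\bar w_a}\p_{w_b}\ell=\tfrac14(2\theta_a\theta_b-\delta_{ab}).
\]
Identify $\theta$ with the characteristic covector $\sum\theta_adt_a$ at $0$. By \eqref{logd} and \eqref{small}, for every close $\mu$ the matrix $H=(h_{ij})$ satisfies
\[
H=H^0(\theta)+O(r+\varepsilon^{1/2}+\eta),\qquad
H^0(\theta)=\begin{pmatrix}\frac12\Lv_{-\theta}&0\\0&\frac14(2\theta\,{}^t\theta-I_k)\end{pmatrix}.
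\]

The lower block has one positive and $k-1$ negative eigenvalues. By $Y(1)$, the matrix $H^0(\theta)$ therefore has either at least three positive eigenvalues, or one positive and $\nu-1$ negative ones. Let $S_q$ denote the sum of the $q$ largest eigenvalues, with $S_0=0$. In both cases the sum of the positive eigenvalues of $H^0(\theta)$ is strictly larger than $S_0$ and $S_2$. By compactness, the difference has a positive lower bound.

Choose a polynomial $\varpi$ such that, on a compact interval containing all these spectra, $c\le\varpi\le1-c$ for some $c>0$, and $x\varpi(x)$ is uniformly close to $\max(x,0)$. The matrix $\Pi=(\pi_{ij})=\varpi(H^0(\theta))$ has entries in $\B$. For small $r,\varepsilon,\eta$,
\begin{equation}\label{pos}
c\le\Pi\le1-c,\qquad \tr(\Pi H)-S_q(H)\ge c_0>0\quad(q=0,2).
\end{equation}

Put $\psi=\psi_{\lambda,\tau}$. We have $(\psi_{ij})=\Lambda H+O(1)$, and $Y_j^*=-\bar Y_j-2\bar Y_j\psi-\operatorname{div}\bar Y_j$. Hence
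\begin{equation}\label{comm}
[Y_i,Y_j^*]=-2\Lambda h_{ij}-\sum\nolimits_la_{ij}^lY_l+\sum\nolimits_lb_{ij}^lY_l^*+O(1).
\end{equation}
Let $f\in C_c^\infty(\Omega)$ have degree $q\in\{0,2\}$, and put $G(f)^2=\sum_j(\|Y_jf\|^2+\|Y_j^*f\|^2)$. Let $\mathcal R$ stand for any term bounded by $C(G(f)+\|f\|)\|f\|$, and let $\iota_j$ be the adjoint of $\omega^j\wedge$. Integration by parts and \eqref{comm} give
\begin{multline*}
\Big\|\sum\omega^j\wedge Y_jf\Big\|^2+\Big\|\sum\iota_jY_j^*f\Big\|^2
=\sum\|Y_jf\|^2+\sum([Y_i,Y_j^*]\iota_jf,\iota_if)\\
\ge\sum\|Y_jf\|^2-2(\Lambda S_q(H)f,f)+\mathcal R,
\end{multline*}
and
\[
\sum(\pi_{ji}Y_if,Y_jf)=\sum(\pi_{ji}Y_j^*f,Y_i^*f)+2(\Lambda\tr(\Pi H)f,f)+\mathcal R .
\]
Split $\sum\|Y_jf\|^2$ according to $I=(I-\Pi)+\Pi$, and use the second formula. By \eqref{pos}, the first expression is at least $cG(f)^2+2c_0\|\Lambda^{1/2}f\|^2+\mathcal R$. For large $\lambda$ we absorb $\mathcal R$ and the zero order part of $\D$, and obtain
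\begin{equation}\label{pure}
G(f)^2+\|\Lambda^{1/2}f\|^2\le C\|Pf\|^2 .
\end{equation}

Next, $\|PV\|^2=\|Pu\|^2+\|Pv\|^2+2\re([N,u],v)$. By \eqref{bil}, \eqref{small} and the formula for $Y_j^*$, the last term is bounded in modulus by
\[
C(\eta+\varepsilon)\big(G(u)+\|\Lambda^{1/2}u\|\big)\|\Lambda^{1/2}v\| .
\]
It is absorbed using \eqref{pure}, and \eqref{C} follows.

For the last assertion, note that $\{h\ge1,\ \ell\le R+1\}$ is compact in $\Omega$, and that the cutoffs $1-\vartheta(\ell-R)$ are uniformly bounded in $\B$. Multiply $V$ by them, regularize, and let $R\to\infty$.
\end{proof}

\subsection{Interior estimates}
For $\tau\in[1,2]$ put $\delta=\lambda^{-3/4}$, $\kappa=\lambda^{1/3}$ and $j_0=10s$. For integers $0\le j\le j_0$ define
\[
\|u\|_l^{(j)}=\|u\|_{l,\,\lambda-j,\,\tau+j\delta},\qquad
\|u\|_l^{(j)+}=\|u\|_{l,\,\lambda+2\kappa-j,\,\tau+j\delta}.
\]
The second norm is the larger. For large $\lambda$, passing from $j$ to $j+1$ multiplies either norm by at most $\exp(-\lambda^{1/4}/2)$. This factor will absorb all powers of $\lambda$. Let
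\[
\chi_j=\vartheta\big(2(h-\tau-j\delta)/\delta-1\big).
\]
This function vanishes for $h\le\tau+(j+\frac12)\delta$ and equals $1$ on $\Omega_{\tau+(j+1)\delta}$.

\begin{lem}\label{reg}
Let $\eta$ be small, $\lambda$ large and $\mu$ close. For $0\le l\le s$, $j<j_0$, and smooth forms of any degrees on $\Omega_{\tau+j\delta}$,
\begin{gather}
\|u\|_{l+1}^{(j+1)}\le\|Pu\|_l^{(j)}+\|u\|_l^{(j)},\qquad
\|u\|_{l+1}^{(j+1)+}\le\|Pu\|_l^{(j)+}+\|u\|_l^{(j)+},\label{E}\\
\|[f,g]\|_l^{(j+1)+}+\|[f,\cdot\,]^*g\|_l^{(j+1)+}\le\|f\|^{(j)}_{\max(s,l+1)}\,\|g\|^{(j)}_{l+1},\label{Q}\\
\|\chi_ju\|_{s+1,0,0}\le\lambda^{-1}\|u\|^{(j)}_{s+1}.\label{X}
\end{gather}
\end{lem}

\begin{proof}
Let $P_0$ be the sum of $\D_{\mu_0}$ and its formal adjoint for $dV$. Modulo first order operators with coefficients in $\B$, we have $P_0^2=-\frac12\sum(E_i\bar E_i+\bar E_iE_i)$. Integrating by parts, and then commuting with the $E^I$, we get $|u|_{l+1}\le C(|P_0u|_l+|u|_l)$ for $u\in C_c^\infty(\Omega)$.

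The coefficients of $(P-P_0)u$ are sums of terms $b\,E^I(\alpha/\rho)E^Ju$ with $|I|+|J|\le1$, $b\Lambda u$, and $b\Lambda(\alpha/\rho)u$. Here $b\in\B$, and $\alpha$ may be conjugated. If $u$ vanishes outside $\Omega_1$, then \eqref{sob} gives $|(P-P_0)u|_l\le C\eta|u|_{l+1}+C|\Lambda u|_l$. For small $\eta$ we conclude that
\begin{equation}\label{unw}
|u|_{l+1}\le C(|Pu|_l+|\Lambda u|_l).
\end{equation}
The cutoffs $1-\vartheta(\ell-R)$ and Fatou's lemma remove the assumption of compact support.

Let $(\lambda',\tau')$ be the parameters of the norm on the right hand side of the estimate to be proved. Put $\phi=\exp\psi_{\lambda'-1/2,\tau'}$. On $\Omega_{\tau'}$, for every $K$,
\begin{gather*}
|E^I(\chi_j\phi)|\le C(\Lambda/\delta)^{|I|}\phi,\qquad |E^I\phi^{-1}|\le C\Lambda^{|I|}\phi^{-1},\\
\Lambda^Ke^{-(h-\tau')/2}\le C_K\lambda^K .
\end{gather*}
Apply \eqref{unw} to $\chi_j\phi u$, and estimate the zero order operator $[P,\chi_j\phi]$ by these bounds and \eqref{sob}. We obtain \eqref{E} with the factor $C\lambda^Ce^{-(\lambda'-1)\delta}$ on the right. This factor is less than $1$ for large $\lambda$.

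The expression $[f,\cdot\,]^*g$ also has the form \eqref{bil}, with $f$ conjugated and $b\in\B+\Lambda\B$. Apply \eqref{sob}, with $l'=\max(s-1,l)$, to $\chi_j\phi E^If$ and $\chi_j\phi E^Jg$. Now $\lambda'=\lambda-j$, so $2\lambda'-1\ge\lambda+2\kappa$. Hence, on $\Omega_{\tau'+\delta}$,
\[
\Lambda^K\rho^{-1}\exp\psi_{\lambda+2\kappa-j-1,\tau'+\delta}\le C_K\lambda^Ke^{-\lambda\delta}\phi^2 .
\]
This gives \eqref{Q}. Finally, \eqref{X} holds because $|E^I\chi_j|\le C\delta^{-|I|}$, while $\psi_{0,0}\le\psi_{\lambda',\tau'}-\lambda'\delta/2$ on $\supp\chi_j$.
\end{proof}

\section{Complete integrability under condition $Y(1)$}\label{s4}

\begin{thm}\label{thmB}
A smooth $CR$ manifold of any type $(n,k)$ which satisfies $Y(1)$ at $p_0$ is embeddable at $p_0$.
\end{thm}

We fix $r$ and $\eta$, and an upper bound for $\varepsilon$, so that the lemmas of \S\ref{s3} hold. The theorem will follow by iterating the next statement.

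\begin{lem}\label{step}
There is $\lambda_*$, independent of $\varepsilon$, with the following property. Let $\lambda\ge\lambda_*$ and $\tau\in[1,2]$. Let $\mu$ be close, with $\Delta=\|N(\mu)\|_{s,\lambda,\tau}\le1$. Then there is a smooth $\mu'$ on $\Omega$, equal to $\mu$ outside $\Omega_1$, such that
\[
\|\mu'-\mu\|_{s+1,0,0}\le\Delta,\qquad \|N(\mu')\|_{s,\,\lambda+\kappa,\,\tau+j_0\delta}\le\Delta/2 .
\]
\end{lem}

\begin{proof}
We write $u\in\Ot_l$ if $\|u\|_l^{(j)}\le C\Delta$, and $u\in\Ot_l^+$ if $\|u\|_l^{(j)+}\le C\Delta$. The index $j$ starts at $0$ and increases by one at each use of an estimate. It will not exceed $3s+10<j_0-1$. By hypothesis, $N\in\Ot_s$.

\emph{An approximate solution of the linearized equation.}
Complete the space of sums of forms of degrees $0$ and $2$ in $C_c^\infty(\Omega_\tau)$ for the norm $\|PV\|$. By \eqref{C} and the Riesz theorem, the completion contains a $V=u+v$ with $(PV,PV')=(N,V')$ for all test forms $V'$ of these degrees, and $\|V\|+\|PV\|\le C\Delta$. The principal symbol of $P^2$ is scalar and elliptic, so $V$ is smooth on $\Omega_\tau$.

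Write $PV=\beta+\gamma$, where $\beta=\D u+\D^*v$ has degree $1$ and $\gamma=\D v$ has degree $3$. The equations for $V$ read
\begin{equation}\label{sys}
\D^*\beta=0,\qquad \D\beta+\D^*\gamma=N .
\end{equation}
Therefore $P(\beta+\gamma)=N+[N,v]$. Suppose that $V,\beta,\gamma\in\Ot_l$ for some $l<s$; this is true for $l=0$. Then \eqref{E} gives $V\in\Ot_{l+1}$, next \eqref{Q} gives $[N,v]\in\Ot_l$, and then \eqref{E} gives $\beta,\gamma\in\Ot_{l+1}$. Thus $\beta,\gamma\in\Ot_s$.

The error $f=N-\D\beta=\D^*\gamma$ belongs to $\Ot_0$, because $\D$ has bounded coefficients. By \eqref{alg} and \eqref{Q},
\begin{equation}\label{Pf}
Pf=-\D^2\beta+(\D^2)^*\gamma=-[N,\beta]+[N,\cdot\,]^*\gamma\in\Ot_{s-1}^+ .
\end{equation}

\emph{The error decays faster than the weight.}
We claim that $f\in\Ot_0^+$. Let $j$ be the current index, put $\tau'=\tau+j\delta$, and let $\|\cdot\|$ refer to the weight $\psi_{\lambda,\tau'}$. For $R>1$ set
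\[
\phi_R=e^{-j(h-\tau')}\min\big(e^{2\kappa(h-\tau')},R\big),\qquad f_R=\chi_j\phi_Rf .
\]
Then $\|f_R\|\le R\|f\|_0^{(j)}<\infty$. The form $Pf_R$ is a sum of three terms.
\begin{itemize}
\item The term $\chi_j\phi_RPf$ has norm at most $\|Pf\|_0^{(j)+}\le C\Delta$.
\item The term in which $\phi_R$ is differentiated has norm at most $C\kappa\|f_R\|$.
\item The term in which $\chi_j$ is differentiated is supported where $h-\tau'\le\delta$. Since $\kappa\delta\le1$, its norm is at most $C\delta^{-1}\|f\|_0^{(j)}\le C\delta^{-1}\Delta$.
\end{itemize}
As $f_R$ has degree $2$, Lemma~\ref{carl} yields
\[
\sqrt\lambda\,\|f_R\|\le C\kappa\|f_R\|+C\delta^{-1}\Delta .
\]
Since $\kappa=o(\sqrt\lambda)$, we get $\|f_R\|\le C\delta^{-1}\Delta$, uniformly in $R$. Letting $R\to\infty$, we obtain
\[
\|f\|_0^{(j+1)+}\le Ce^{-\lambda\delta}\delta^{-1}\Delta\le\Delta,
\]
which proves the claim.

\emph{The new structure.}
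By the claim, \eqref{Pf} and the estimate \eqref{E}, we have $f\in\Ot_s^+$. (The $s$ uses of \eqref{E} count as one step: iterate \eqref{unw} with nested cutoffs in the same layer, dividing the loss of one unit in the weight into $s$ equal parts.) By \eqref{sys}, $P\beta=N-f\in\Ot_s$, so $\beta\in\Ot_{s+1}$. Now \eqref{Q} gives $[\beta,\beta]\in\Ot_s^+$, and hence
\[
N(\mu-\beta)=f+\tfrac12[\beta,\beta]\in\Ot_s^+ .
\]
Take $\mu'=\mu-\chi_j\beta$, with $j$ the current index. The first estimate of the lemma follows from \eqref{X}. For the second, note that $\mu'=\mu-\beta$ on $\Omega_{\tau+j_0\delta}$ and that $2\kappa-j_0\ge\kappa$. Passing from $j$ to $j_0$ replaces the constant $C$ by one smaller than $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Define $\tau_0=1$ and
\[
\lambda_{i+1}=\lambda_i+\lambda_i^{1/3},\qquad \tau_{i+1}=\tau_i+j_0\lambda_i^{-3/4}.
\]
We have
\[
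\sum\lambda_i^{-3/4}=\sum(\lambda_{i+1}-\lambda_i)\lambda_i^{-13/12}\le C\lambda_0^{-1/12}.
\]
So we can fix $\lambda_0\ge\lambda_*$ such that $\tau_i\le2$ for all $i$. Since $h\le\ell$ and $\rho<\varepsilon$ on $\Omega$, by \eqref{flat} we can then fix $\varepsilon$ so small that $\|N_0\|_{s,\lambda_0,1}\le\eta/2$.

Starting from $\alpha_0=0$, Lemma~\ref{step} produces inductively close forms $\mu_0+\alpha_i$ with
\[
\|N(\mu_0+\alpha_i)\|_{s,\lambda_i,\tau_i}\le2^{-i-1}\eta,\qquad
\|\alpha_{i+1}-\alpha_i\|_{s+1,0,0}\le2^{-i-1}\eta .
\]
The limit $\alpha$ satisfies $\|\alpha\|_{s+1,0,0}\le\eta$, and $N(\mu_0+\alpha)=0$ on $\Omega_2$.

As $W'\to\infty$, the sequence $e^{Kh}\alpha_i$ converges for the norm $|\cdot|_{s+1}$, for every $K$. By \eqref{sob}, $\alpha$ is of class $C^{2\nu+1}$, and $E^I\alpha=O(e^{-Kh})$ for $|I|\le2\nu+1$. Near $0$ the function $e^{-h}$ is comparable to $\rho$, and passing to Euclidean coefficients and derivatives costs only a fixed power of $\rho$. Thus $\alpha$, extended by zero on $M$, is of class $C^{2\nu+1}$ on a full neighborhood of $0$, and is $O(\rho^K)$ for all $K$. By continuity $N(\mu_0+\alpha)=0$ on that neighborhood.

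Let $Z=(Z_1,\dots,Z_\nu)$ be the $C^1$ holomorphic coordinates given by (F3). They satisfy
\begin{equation}\label{XZ}
X_jZ=O(\rho^K)\quad\text{for all $K$ and } 1\le j\le\nu .
\end{equation}
In particular $L_jZ=0$ on $M$. The $dZ_l(0)$ span the same space as $dz,dw$, so their restrictions to $T_0M$ are independent.

It remains to show that $Z|_M$ is smooth. The system $X=(X_1,\dots,X_\nu)$ has smooth coefficients and injective symbol. It therefore has a pseudodifferential left parametrix of order $-1$, whose kernel satisfies $|\p_p^J\mathcal G(p,q)|\le C_J|p-q|^{1-2\nu-|J|}$. If $\chi$ is a cutoff equal to $1$ near $0$, then near $0$ the function $Z(p)$ differs by a smooth function from
\[
\int\mathcal G(p,q)\,(\chi XZ)(q)\,dq .
\]
For $p\in M$ we have $|p-q|\ge\rho(q)$. By \eqref{XZ}, we can differentiate along $M$ under the integral sign any number of times. Hence $Z|_M$ is smooth.
\end{proof}

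\begin{cor}
The following smooth $CR$ manifolds are embeddable at every point:
\begin{enumerate}
\item strictly pseudoconvex hypersurfaces of real dimension five;
\item more generally, Levi nondegenerate hypersurfaces of signature $(p,q)$, with $p\neq1$ and $q\neq1$;
\item manifolds of any codimension whose Levi forms $\Lv_\xi$, $\xi\ne0$, all have at least two eigenvalues of each sign. \qed
\end{enumerate}
\end{cor}

\section{The Levi form criterion and a global example}\label{s5}
\subsection{Sharpness of condition $Y(1)$}
After a choice of bases, the Levi form at a point is a linear map $\xi\mapsto\mathfrak l_\xi$ from $\R^k$ to the Hermitian forms on $\C^n$.

\begin{thm}\label{thmC}
For any such map $\mathfrak l$ the following are equivalent:
\begin{enumerate}
\item $\mathfrak l$ satisfies $Y(1)$;
\item every smooth $CR$ structure of type $(n,k)$ with Levi form $\mathfrak l$ at a point is embeddable at that point;
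\item no smooth $CR$ structure of type $(n,k)$ with Levi form $\mathfrak l$ at a point is nowhere solvable.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{thmB} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is clear. Suppose that (1) fails. Then, for some $\xi\ne0$, the largest eigenvalue of $\mathfrak l_\xi$ is nonnegative and the others are nonpositive. Take this $\xi$ as the first basis vector. By \eqref{levi}, $\mathfrak l$ is the Levi form at $0$ of a manifold $\im w=F(z)$, where $F_2,\dots,F_k$ are Hermitian forms and
\begin{gather*}
F_1=G(z')-f(z_1),\\
f=\epsilon_1|z_1|^2+|z_1|^4,\qquad G=\sum\nolimits_{j\ge2}\epsilon_j|z_j|^2+|z'|^4,\qquad\epsilon_j\ge0 .
\end{gather*}
In the notation of \S\ref{s2}, $\Lv_{\xi^0}(L_1,L_1)=2\epsilon_1+8|z_1|^2$, which is positive for $z_1\ne0$.

Let $z^0\in B$, with $(z^0)'\ne0$ if $n\ge2$. Put $w^0=t'+iF(z^0)$ and
\begin{multline*}
\psi_{t'}=w_1-w_1^0+i\Big(f(z_1)-f(z_1^0)+|z_1-z_1^0|^2\\
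-2\sum_{j\ge2}G_{z_j}(z^0)(z_j-z_j^0)+c\sum_a(w_a-w_a^0)^2\Big).
\end{multline*}
The function $G$ is convex, with positive definite Hessian at $(z^0)'$. Hence, for some $c_1>0$ independent of $c$, we have on $\bar U$
\[
\im\psi_{t'}\ge c_1|z-z^0|^2+c\big(|t-t'|^2-|F(z)-F(z^0)|^2\big).
\]
So \eqref{peak} holds for small $c>0$. Lemma~\ref{sum} gives a nowhere solvable structure with the same Taylor series at $0$, and (3) fails.
\end{proof}

\subsection{The Lorentzian quadric}
Let $\nu=n+1\ge2$ and
\[
Q=\{|Z_0|^2+|Z_1|^2=|Z_2|^2+\dots+|Z_\nu|^2\}\subset\mathbb{CP}^\nu,\qquad D=Q\cap\{Z_0=0\}.
\]
In the coordinates $\zeta_l=Z_l/Z_0$, the manifold $Q\setminus D$ has equation $\sum_{l\ge2}|\zeta_l|^2=1+|\zeta_1|^2$, and $z_1=\zeta_1$ is a proper function on it. The definitions of admissible functions and of $\Zt^\sigma$, by \eqref{theta}, make sense on all of $Q\setminus D$. They are compatible with unitary changes of $(\zeta_2,\dots,\zeta_\nu)$.

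After such a change, a given point has $\zeta_2=\dots=\zeta_n=0$. It then has a neighborhood $U=B\times B'$ with coordinates $z=(\zeta_1,\dots,\zeta_n)$ and $t=\arg\zeta_\nu$, in which
\[
-i\log\zeta_\nu=t-\tfrac i2\log(1+|z_1|^2-|z'|^2).
\]
By \eqref{levi}, $\Lv_{\xi^0}(L_1,L_1)=(1-|z'|^2)|\zeta_\nu|^{-4}>0$ on $\bar U$ if $U$ is small. Using $\zeta_\nu$ in place of $-i\log\zeta_\nu$ only rescales $T_\nu$, and does not affect the proof of Lemma~\ref{beam}. For $p\in U$, the function
\[
\psi_p=\frac{i}{2|\zeta_\nu(p)|^2}\Big(2+|\zeta_1|^2+|\zeta_1(p)|^2+|\zeta_1-\zeta_1(p)|^2-2\sum_{l\ge2}\zeta_l\overline{\zeta_l(p)}\Big)
\]
is admissible on $Q\setminus D$. It satisfies $\psi_p(p)=0$, $\p_t\psi_p(p)=1$ and
\[
\im\psi_p=\frac{|\zeta-\zeta(p)|^2}{2|\zeta_\nu(p)|^2}\quad\text{on all of } Q\setminus D.
\]
The corrections in Lemma~\ref{beam} are therefore globally defined, compactly supported in $Q\setminus D$, and arbitrarily small in $C^\infty$.

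Take a locally finite covering of $Q\setminus D$ by relatively compact charts of this kind. Carry out the construction of Lemma~\ref{sum} for all of them, in a single enumeration. Each correction meets finitely many $\bar U$, so the positivity conditions can be preserved. If the corrections decrease fast enough, the structures converge in $C^\infty(Q)$ to a $CR$ structure which is close to the standard one, agrees with it to infinite order along $D$, and is nowhere solvable on $Q\setminus D$.

Finally, let $u$ be a $CR$ distribution near a point of $D$. Exchanging $Z_0$ and $Z_1$ shows that (F2) applies there with $x'=Z_0/Z_1$. Thus $du$ depends continuously on $x'$. It vanishes for $x'\ne0$, and hence identically. We have obtained the following.

\begin{thm}
The Lorentzian quadric $Q$ carries nowhere solvable $CR$ structures arbitrarily close, in the $C^\infty$ topology, to the standard one. \qed
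\end{thm}

\end{document}
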